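\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\bL{\mathbb{L}}
\def\bX{\mathbb{X}}
\def\cF{\mathcal{F}}
\def\cY{\mathcal{Y}}
\def\cC{\mathcal{C}}
\def\fh{\mathfrak{h}}
\def\fK{\mathfrak{K}}
\def\bP{\mathbf{P}}
\def\be{\mathbf{e}}
\def\one{\mathbf{1}}
\def\dG{\mathrm{d}\Gamma}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[Stability of the gap for continuum fermions]{On the stability of the spectral gap for interacting fermions in the continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study fermions in continuous space whose one-particle Hamiltonian is a magnetic Schr\"odinger operator with a gap at the Fermi energy. For lattice fermions it is known that weak interactions do not close the many-body gap. In the continuum the question has been open, even for interactions with an ultraviolet regularization. We prove that the ground state remains unique and gapped, uniformly in the volume, for genuine pair potentials with no regularization. In every dimension the result covers stable potentials with an integrable decreasing majorant, including screened Coulomb potentials. In dimensions one and two it also covers bounded potentials of either sign. As a consequence, weak interactions do not change the flux-averaged Hall conductance of filled Landau levels. The proof combines almost diagonalization by a windowed transform with $\ell^1$ estimates for time-sliced products.
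\end{abstract}
\maketitle

\section{Introduction and main results}

Band theory explains insulators by neglecting the interaction between electrons. If the Fermi energy lies in a gap of the one-particle Hamiltonian, then every excitation of the Fermi sea costs a fixed amount of energy. The same picture underlies the integer quantum Hall effect. It is far from obvious that it survives the interaction: the interaction energy is extensive, so ordinary perturbation theory only reaches couplings that shrink as the volume grows.

\subsection{The stability problem}
On a lattice the problem is solved. Stability of the gap of free fermions was proved by Hastings \cite{Has}, De Roeck and Salmhofer \cite{DRS} and Koma \cite{Koma}. Giuliani, Mastropietro and Porta \cite{GMP} proved that weak interactions leave the Hall conductivity unchanged. These works rely on convergent fermionic expansions, or on Lieb--Robinson bounds in the manner of \cite{BHM}, and they use that the local terms of the Hamiltonian are bounded.

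Much less is known for the Schr\"odinger equation, which lattice models are meant to approximate. Feldman, Kn\"orrer and Trubowitz \cite{FKT} constructed the Green's functions of an insulator with an ultraviolet cutoff. Gebert, Nachtergaele, Reschke and Sims \cite[Sec.~1]{GNRS} conjectured that a band gap persists under weak interactions smeared with a Gaussian, and the problem is recorded as open in \cite[Sec.~1]{HLS}. Lieb--Robinson bounds are available for smeared interactions \cite{GNRS,HLS} and, very recently, for fermions in one dimension \cite{LLS}. We know of no proof of a volume-independent gap for a genuine pair potential.

There is an obstruction beyond the unboundedness of the kinetic energy. Placing $N$ fermions in a small ball costs a kinetic energy of order $N^{1+2/d}$, while their interaction is of order $N^2$. Hence, if $d\ge3$ and the potential is attractive at short distance, the Hamiltonian is unbounded below at arbitrarily weak coupling, as in Dyson's argument \cite{Dyson}. A proof in dimension three must therefore use the sign of the coupling, which the lattice proofs do not.

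\subsection{Main results}
Let $\Lambda=\R^d/\ell\Z^d$, $\ell\ge1$, and let $|x-y|$ be the distance on this torus. Let $\nabla_A=\nabla-iA$ be a smooth unitary connection on a Hermitian line bundle over $\Lambda$; in other words, magnetic periodic boundary conditions are allowed. On the space $\fh$ of square integrable sections we consider
\[
h=\nabla_A^*\nabla_A+V,
\]
where $V$ is real and includes the chemical potential. We assume throughout that
\begin{equation}\label{H}
\|V\|_\infty\le V_0,\qquad \operatorname{spec}(h)\cap(-g,g)=\emptyset
\end{equation}
for some $V_0,g>0$. The potential need not be periodic on any scale below $\ell$, and no bound on $A$ is required. We denote by $P$ the spectral projection of $h$ on $(-\infty,0)$ and by $N_0$ its rank.

The pair potential is a real measurable function $v(x,y)=v(y,x)$ on $\Lambda\times\Lambda$ such that
\begin{equation}\label{V}
|v(x,y)|\le\varrho(|x-y|),\qquad \int_{\R^d}\varrho(|x|)\,dx<\infty,
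\end{equation}
for some non-increasing $\varrho:(0,\infty)\to[0,\infty)$. On the fermionic Fock space over $\fh$ we set
\[
H_\lambda=\bigoplus_{N\ge0}\Big(\sum_{j=1}^N h_j+\lambda\sum_{1\le i<j\le N}v(x_i,x_j)\Big).
\]
Each summand is defined by its quadratic form, on the functions for which the kinetic energy and the expectation of $\sum|v(x_i,x_j)|$ are finite. We call $H_\lambda$ \emph{$\gamma$-gapped} if it is bounded below, the bottom $E$ of its spectrum is a simple eigenvalue whose eigenvector has $N_0$ particles, and there is no spectrum in $(E,E+\gamma)$. Clearly $H_0$ is $g$-gapped.

Our first result concerns low dimensions, where the sign plays no role.

\begin{theorem}\label{thm low}
Let $d\le2$ and let $\varrho$ be bounded. For every $0<\gamma<g$ there exist $\lambda_0,\ell_0>0$, depending only on $d,g,\gamma,V_0,\varrho$, such that $H_\lambda$ is $\gamma$-gapped for all $|\lambda|\le\lambda_0$ and $\ell\ge\ell_0$.
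\end{theorem}

The main result holds in any dimension and allows singular potentials. It requires stability with a margin: for some $c_0\in(0,1]$, every $N$ and almost all $x_1,\dots,x_N\in\Lambda$,
\begin{equation}\label{S}
\sum_{i\ne j}v(x_i,x_j)\ge c_0\sum_{i\ne j}\Big(|v(x_i,x_j)|+\one_{\{|x_i-x_j|\le c_0\}}\Big)-\frac N{c_0}.
\end{equation}
This holds for every $v\ge0$ with a positive lower bound near the diagonal. It also holds when $\varrho$ is bounded and $v$ is superstable in the sense of Ruelle \cite{Ruelle}.

\begin{theorem}\label{thm main}
Let $d\ge1$ and assume \eqref{S}. For every $0<\gamma<g$ there exist $\lambda_0,\ell_0>0$, depending only on $d,g,\gamma,V_0,\varrho,c_0$, such that $H_\lambda$ is $\gamma$-gapped for all $0\le\lambda\le\lambda_0$ and $\ell\ge\ell_0$.
\end{theorem}

Examples are the Yukawa potential $e^{-r}/r$ for $d=3$ and the gate-screened Coulomb potential $r^{-1}-(r^2+a^2)^{-1/2}$ for $d=2$, where $r=|x-y|$. We saw above that stability cannot be dropped when $d\ge3$. Nor can integrability. If $v\ge c(1+r)^{-\alpha}$ with $\alpha<d$ and $N_0\ge c\ell^d$, then the energy of $N_0$ particles is at least $-V_0N_0+c'\lambda\ell^{-\alpha}N_0(N_0-1)$. For $\lambda>0$ and large $\ell$ this exceeds the energy of the vacuum.

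Niu, Thouless and Wu \cite{NTW} and Avron and Seiler \cite{AS} identified the flux-averaged Hall conductance with $1/2\pi$ times the Chern number of the ground state bundle over the torus of fluxes. They \emph{assume} that the ground state is simple and isolated for all fluxes. We can now verify this, at a coupling independent of the size of the sample.

\begin{corollary}\label{cor hall}
Let $d=2$ and let $\nabla_A$ have constant curvature $B>0$, so that $B\ell^2\in2\pi\Z$. Let $\nu\ge1$ be an integer, $V_1$ a real potential with $\|V_1\|_\infty\le B-g$, and
\[
h_\theta=\nabla_{A+\theta/\ell}^*\nabla_{A+\theta/\ell}+V_1-2\nu B,\qquad\theta\in\R^2.
\]
Let $v,\gamma,\lambda,\ell$ be as in Theorem \ref{thm low} or Theorem \ref{thm main}, with $V_0=(2\nu+1)B$, and assume that $r\varrho(r)$ is bounded. Then $H_\lambda$ is $\gamma$-gapped for every $\theta$. Its ground state bundle over $\R^2/2\pi\Z^2$ has the Chern number of $\nu$ filled Landau levels, namely $\nu$ with the usual orientation.
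\end{corollary}

Our use of almost diagonalization is in the spirit of the work of Nicola and Trapasso \cite{NT} on the Feynman--Trotter formula. They control a product of many time slices by treating the quadratic Hamiltonian exactly and measuring the rest in the Sj\"ostrand class. The norm of that class is an $\ell^1$ norm of the off-diagonal decay after a windowed transform, and it is submultiplicative. A rough potential is split into a large tractable part and a part that is small in this norm. Our argument has some analogous features, in imaginary time and in Fock space; no theorem of \cite{NT} is used directly.

The windowed transform, with a wide window, makes the one-particle energy diagonal up to an error with small relative $\ell^1$ norm. It maps into a larger space, so it introduces auxiliary particles. The main new point is to let these particles interact exactly like the physical ones. The dangerous part of the interaction, of order $N^2$, then conserves the number of particles in each window. It can be kept in the unperturbed operator, where only its stability is needed.

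Several further ingredients are borrowed. The doubling which turns the Fermi sea into a product state goes back to \cite{Has}, and partitions of unity in Fock space to \cite{DG}. The expansion of Section \ref{sec lattice} follows Kennedy and Tasaki \cite{KT} and especially Yarotsky \cite{Yar}, who treated relatively bounded perturbations by analyticity in the couplings. We need a version with fermions, a non-commuting unperturbed part and merely summable interactions, and we prove it in full.

We do not treat the unscreened Coulomb interaction with a neutralizing background, and we do not remove the flux average in Corollary \ref{cor hall}. Both questions deserve further study.

Sections \ref{sec prelim} and \ref{sec lemmas} collect notation and auxiliary results. Section \ref{sec lattice} contains the estimate for time-sliced products. The results stated above are proved in Section \ref{sec proof}.

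\section{Preliminary results}\label{sec prelim}

\subsection{Notation}
We write $q[\psi]$ for the value of a quadratic form, or of the form of an operator $q$. Inequalities between operators are meant in the form sense. Outside Section \ref{sec lattice}, the letters $C,c$ denote positive constants depending only on $d,g,V_0,\varrho,c_0$. We identify $\fh$ with $L^2(\Lambda)$ by a measurable unit section, and set $\|f\|_{H^1_A}^2=\|f\|^2+\|\nabla_Af\|^2$. By \eqref{H}, the form $e[f]=\||h|^{1/2}f\|^2$ satisfies
\begin{equation}\label{equiv}
e[f]\ge g\|f\|^2,\qquad c\|f\|_{H^1_A}^2\le e[f]\le C\|f\|_{H^1_A}^2 .
\end{equation}

\subsection{Particles and holes}\label{sec ph}
We denote by $\cF(\fK)$ the fermionic Fock space over $\fK$, by $\Omega$ its vacuum and by $\dG$ the second quantization. Let $\fK$ be an $L^2$ space and $\bP$ an orthogonal projection of finite rank on it. Let $\mathsf b,\mathsf c$ be the annihilation operators of the two summands in $\cF(\fK\oplus\fK)$. The operators
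\begin{equation}\label{Psi}
\Psi(F)=\mathsf b((1-\bP)F)+\mathsf c^*(\overline{\bP F}),\qquad F\in\fK,
\end{equation}
satisfy the canonical anticommutation relations. They act on the first factor of $\cF(\mathfrak q)\otimes\cF(\mathfrak q^\perp)$, where $\mathfrak q=(1-\bP)\fK\oplus\overline{\bP\fK}$ and the bar is complex conjugation.

The particle--hole transformation is a unitary map $\cF(\mathfrak q)\to\cF(\fK)$. It sends $\Psi(F)$ to the standard annihilation operator and $\Omega$ to the Slater determinant of $\operatorname{Ran}\bP$. If $\be\ge0$ commutes with $\bP$, it sends the restriction of $\dG(\be\oplus\bar\be)$ to $\dG(\be(1-2\bP))+\operatorname{Tr}(\be\bP)$.

\subsection{Polymer expansions}
We shall consider finite collections of objects $\sigma$, each with a non-empty \emph{support} in a finite set $\bX$. We write $|\sigma|$ for the cardinality of the support, and $\sigma\ni x$ if the support contains $x$. A non-empty set of objects is \emph{connected} if the relation of having intersecting supports makes it a connected graph. The support of a set of objects is the union of their supports.

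We use the theorem of Koteck\'y and Preiss in the following form.

\begin{theorem}[\cite{KP}]\label{thm KP}
Let finitely many objects $\pi$, called polymers, carry weights $w(\pi)\in\mathbb C$ and numbers $t(\pi)\ge0$. Let $Z=\sum\prod w(\pi)$, the sum running over all sets of polymers with pairwise disjoint supports. Assume that
\begin{equation}\label{KPcond}
\sum_{\pi\ni x}|w(\pi)|e^{|\pi|+t(\pi)}\le1\qquad\text{for all }x\in\bX .
\end{equation}
Then $Z=\exp\sum_{\cC}w^T(\cC)$, where $\cC$ runs over the connected sets of polymers, called clusters. The number $w^T(\cC)$ depends only on the weights and the intersection graph of the polymers in $\cC$, and
\begin{equation}\label{KPbound}
\sum_{\cC\ni x}|w^T(\cC)|\exp\sum_{\pi\in\cC}t(\pi)\le1\qquad\text{for all }x\in\bX .
\end{equation}
\end{theorem}

To obtain \eqref{KPbound} from the statement in \cite{KP}, add a polymer of weight zero with support $\{x\}$.

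\section{Technical lemmas}\label{sec lemmas}

We start with a standard consequence of the method of Combes and Thomas \cite{CT}.

\begin{lemma}\label{lem kernel}
The integral kernels of $P$ and $hP$ are bounded by $Ce^{-c|x-y|}$.
\end{lemma}

\begin{proof}
Consider the boundary of the rectangle with vertices $\pm ig$ and $-V_0-g\pm ig$. It encloses the negative spectrum of $h$ and stays at distance at least $g$ from the whole spectrum. For $\zeta$ on it, $(\zeta-h)^{-1}$ maps the dual of $H^1_A$ to $H^1_A$ with norm at most $C$. If $\varphi$ is real and $|\nabla\varphi|\le c\le 1/2$, the form $e^{\varphi}he^{-\varphi}-h$ has norm $O(c)$ on $H^1_A$. For small $c$, a Neumann series gives $\|e^\varphi(\zeta-h)^{-1}e^{-\varphi}\|\le C$.

For $k=0,1$ write
\[
h^kP=e^{-h}Se^{-h},\qquad S=\frac1{2\pi i}\oint\zeta^ke^{2\zeta}(\zeta-h)^{-1}d\zeta .
\]
The diamagnetic inequality \cite{HSU} gives $|e^{-h}(x,y)|\le Ce^{-|x-y|}$. With $\varphi=c|\cdot-y|$ we obtain
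\[
|h^kP(x,y)|\le\|e^{-\varphi}e^{-h}(\cdot,x)\|\,\|e^\varphi Se^{-\varphi}\|\,\|e^{\varphi}e^{-h}(\cdot,y)\|\le Ce^{-c|x-y|}.\qedhere
\]
\end{proof}

We next introduce the windowed transform. Fix a real $\chi\in C_c^\infty((-1,1)^d)$ with $\sum_{m\in\Z^d}\chi(\cdot-m)^2=1$. Let $L\ge1$ be such that $n=\ell/L$ is an integer, $n\ge4$. Let $\bL=(\Z/n\Z)^d$, with the sup-distance $|z-z'|$. For $z\in\bL$ set
\[
\chi_z(x)=\chi(x/L-z),\qquad B_z=L\big(z+(-1,1)^d\big)\subset\Lambda .
\]
Then
\[
U:\fh\to\fK=\bigoplus_{z\in\bL}L^2(B_z),\qquad Uf=(\chi_zf)_{z\in\bL},
\]
is an isometry. The projection $\Pi=UU^*$ is multiplication by the matrix $(\chi_z(x)\chi_{z'}(x))_{z,z'}$.

Let $\mathcal D$ be the space of those $F=(F_z)$ for which each $F_z$ lies in the $H^1_A$-closure of the smooth sections compactly supported in $B_z$. On $\mathcal D$ define the closed forms
\[
\be_0[F]=\sum_ze[F_z],\qquad \be[F]=e[U^*F]+\be_0[(1-\Pi)F].
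\]
The operator $\be_0=\bigoplus_ze_z$ is diagonal in $z$, and $e_z\ge g$. The operator $\be$ commutes with $\Pi$ and satisfies $\be U=U|h|$. The next lemma says that $\be$ is almost diagonal.

\begin{lemma}\label{lem diag}
We have $\be[F]-\be_0[F]=\sum_{z,z'}\la F_z,J_{zz'}F_{z'}\ra$, where
\[
|\la F_z,J_{zz'}F_{z'}\ra|\le CL^{-1}e^{-c|z-z'|}\,e[F_z]^{1/2}e[F_{z'}]^{1/2}.
\]
\end{lemma}

\begin{proof}
By density we may take $F$ smooth. Regard $\fK$ as a subspace of $\fh\otimes\ell^2(\bL)$, and let $|h|$ act there componentwise. Put $R=|h|U-U|h|$, whose components are $[|h|,\chi_z]$. Expanding and using $U^*U=1$ gives
\[
U|h|U^*+(1-\Pi)|h|(1-\Pi)=|h|-RU^*-UR^*+U(U^*R)U^* .
\]
Therefore
\[
J_{zz'}=\chi_z[|h|,\chi_{z'}]-[|h|,\chi_z]\chi_{z'}+\chi_z\Big(\sum_u\chi_u[|h|,\chi_u]\Big)\chi_{z'} .
\]
Insert $|h|=h-2hP$. We have $[h,\chi_z]=-2\nabla\chi_z\cdot\nabla_A-\Delta\chi_z$, and the cubes $B_z$ have bounded overlap. So the contribution of $h$ maps $H^1_A$ to $L^2$ with norm at most $C/L$, and it vanishes unless $B_z$ meets $B_{z'}$.

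By Lemma \ref{lem kernel}, the contribution of $hP$ has a kernel bounded by $CL^{-1}|x-y|e^{-c|x-y|}$. Since $\operatorname{dist}(B_z,B_{z'})\ge L(|z-z'|-2)$, Schur's test bounds its norm from $L^2(B_{z'})$ to $L^2(B_z)$ by $CL^{-1}e^{-c|z-z'|}$, with a smaller $c$. We conclude by \eqref{equiv}.
\end{proof}

The following form of the Pauli principle is needed only for Theorem \ref{thm low}.

\begin{lemma}\label{lem pauli}
Let $d\le2$ and tile $\Lambda$ by equal cubes $Q$ with side in $[1/2,1]$. Then $\sum_Q\dG(\one_Q)^2\le C\,\dG(|h|)$ on $\cF(\fh)$.
\end{lemma}

\begin{proof}
Let $1\le\mu_1\le\mu_2\le\dots$ be the eigenvalues of the Neumann form $q_Q[f]=\int_Q(|\nabla_Af|^2+|f|^2)$. The diamagnetic inequality for Neumann conditions \cite{HS} gives
\[
k/\mathrm e\le\operatorname{Tr}\exp(-q_Q/\mu_k)\le C\mu_k^{d/2}.
\]
Hence $\mu_k\ge ck$, and so $\dG(q_Q)\ge c\,\dG(\one_Q)^2$. Sum over $Q$ and use \eqref{equiv}.
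\end{proof}

We end with two counting lemmas. The first one is classical.

\begin{lemma}\label{lem tree}
Let finitely many objects $\sigma$ carry weights $p(\sigma)\ge0$ such that $\sum_{\sigma\ni x}p(\sigma)e^{2|\sigma|}\le\log2$ for all $x\in\bX$. Then, for all $x$,
\[
\sum_{\mathcal G\ni x,\ \mathcal G\ \mathrm{connected}}\ \prod_{\sigma\in\mathcal G}p(\sigma)e^{|\sigma|}\le1 .
\]
\end{lemma}

\begin{proof}
Let $F_n-1$ be the maximum over $x$ of the sum restricted to sets of at most $n$ objects, so that $F_0=1$. Remove from $\mathcal G$ the objects containing $x$. Each remaining component can be attached to a point in the support of a removed object, and distinct components use distinct points. If $F_{n-1}\le2$, it follows that
\[
F_n\le\max_x\prod_{\sigma\ni x}\big(1+p(\sigma)e^{|\sigma|}F_{n-1}^{|\sigma|}\big)\le2 .\qedhere
\]
\end{proof}

Let $\cY$ be a finite family of non-empty sets with at most six points each. Put
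\[
\deg z=\#\{Y\in\cY:z\in Y\},\qquad D_Y=\sum_{z\in Y}\deg z .
\]
A \emph{star} with centre $z$ is a list $(z;Y_1,\dots,Y_m)$, $m\ge1$, where the $Y_i$ are distinct sets containing $z$. The order of the $Y_i$ is part of the data.

\begin{lemma}\label{lem star}
The product $\prod_{Y\in\cY}D_Y$ is at most $e^{6|\cY|}$ times the number of ways to partition $\cY$ into stars with distinct centres.
\end{lemma}

\begin{proof}
Expanding the product amounts to choosing a point in each $Y$. If $z$ is chosen $m_z$ times, the corresponding term is
\[
\prod_z(\deg z)^{m_z}\le\prod_zm_z!\,e^{\deg z}\le e^{6|\cY|}\prod_zm_z! .
\]
The factor $\prod_zm_z!$ counts the orderings of the sets assigned to each point.
\end{proof}

\section{Time-sliced products on a lattice}\label{sec lattice}

In this section $\bL$ is any finite set with a symmetric reflexive relation $\sim$, for which each site has at most $D_0$ neighbours. For $X\subset\bL$ let $X^+$ be the set of neighbours of sites of $X$. We call $X_1,X_2$ \emph{separated} if $X_1^+\cap X_2=\emptyset$.

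Let $\cF=\cF(\bigoplus_{z\in\bL}\mathfrak k_z)$, where the $\mathfrak k_z$ are Hilbert spaces, and let $n_z$ be the number operator of $\mathfrak k_z$. Let $\cF_X\subset\cF$ be the subspace on which $n_z=0$ for all $z\notin X$. For disjoint $X_1,X_2$, the exterior product identifies $\cF_{X_1}\otimes\cF_{X_2}$ with $\cF_{X_1\cup X_2}$. We make three assumptions.

\begin{enumerate}
\item[(A1)] $K$ is self-adjoint and commutes with every $n_z$. Moreover $K\Omega=0$ and $K\ge g_1\sum_zn_z$, where $g_1>0$.
\item[(A2)] For $Y\subset\bL$ with $1\le|Y|\le6$, $\Phi_Y$ is a symmetric form on the form domain of $K$. It is invariant under the parity $(-1)^{\sum n_z}$ and under $e^{isn_z}$ for $z\notin Y$, $s\in\R$. There are numbers $\epsilon_Y\ge0$ and forms $\kappa_z\ge0$ with $\sum_z\kappa_z\le K$ such that
\[
|\Phi_Y[\psi]|\le\epsilon_Y\Big(\|\psi\|^2+\sum_{z\in Y}\kappa_z[\psi]\Big).
\]
\item[(A3)] Let $X_1,X_2$ be separated. On $\cF_{X_1}\otimes\cF_{X_2}$ the operator $K$ is the tensor sum of its restrictions to the two factors. If $Y\subset X_1$, then $\Phi_Y$ is its restriction to $\cF_{X_1}$ tensored with the identity.
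\end{enumerate}

No upper bound on $K$ is assumed.

\begin{proposition}\label{prop lattice}
For $0<\gamma<g_1$ there is $\delta=\delta(D_0,g_1,\gamma)\in(0,1)$ with the following property. If
\[
\sup_z\sum_{Y\ni z}\epsilon_Y\le\delta,
\]
then the bottom $E$ of the spectrum of the form sum $H=K+\sum_Y\Phi_Y$ is a simple eigenvalue, its eigenvector is not orthogonal to $\Omega$, and $H$ has no spectrum in $(E,E+\gamma)$.
\end{proposition}

\begin{proof}
Discard the sets $Y$ with $\epsilon_Y=0$. Fix $\eta\in(0,1/4)$ with $g_2:=(1-2\eta)g_1>\gamma$, and assume $\delta\le\eta$. The time step $\tau>0$ will be chosen in Step 3.

\emph{Step 1: one time slice.} Put $T(\zeta)=\exp(-\tau(K+\sum_Y\zeta_Y\Phi_Y))$ and $T=e^{-\tau H}$. By inclusion and exclusion,
\begin{equation}\label{IE}
T=\sum_{\cY}T_\cY,\qquad T_\cY=\sum_{\cY'\subset\cY}(-1)^{|\cY\setminus\cY'|}\,T(\one_{\cY'}),
\end{equation}
where $\cY$ runs over all families of sets $Y$. Let $Q_S$ be the projection on the subspace where $n_z\ge1$ for $z\in S$ and $n_z=0$ for $z\notin S$. We claim that
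\begin{equation}\label{slice}
\|T_\cY Q_S\|\le e^{-\tau g_2|S|}\prod_{Y\in\cY}C_1\epsilon_YD_Y,\qquad C_1=\eta^{-1}e^{\tau(6g_2+2\eta)}.
\end{equation}

Let $R_Y=\eta/(\epsilon_YD_Y)$, and let $\zeta$ be supported in $\cY$ with $|\zeta_Y|\le1+R_Y$. Since $D_Y\ge\deg z$ for $z\in Y$, we have $\sum_{Y\ni z}|\zeta_Y|\epsilon_Y\le\delta+\eta\le2\eta$ for every $z$. Therefore
\[
\Big|\sum_Y\zeta_Y\Phi_Y[\psi]\Big|\le2\eta K[\psi]+2\eta|\cY|\,\|\psi\|^2 .
\]
So the forms $K+\sum\zeta_Y\Phi_Y$ are closed and sectorial with a fixed domain, and $T(\zeta)$ is holomorphic near this polydisc \cite[Secs.~VII.4 and IX.2]{Kato}.

Let $S'=S\setminus\bigcup\cY$. The subspace on which $n_z\ge1$ for all $z\in S'$ reduces these forms and contains the range of $Q_S$. On it their real part is at least
\[
g_2|S'|-2\eta|\cY|\ge g_2|S|-(6g_2+2\eta)|\cY| .
\]
This bounds $\|T(\zeta)Q_S\|$. Now $T_\cY$ is the integral over $[0,1]^\cY$ of the mixed derivative $\prod_{Y\in\cY}\partial_{\zeta_Y}T(\zeta)$. Cauchy's estimate with radii $R_Y$ gives \eqref{slice}.

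\emph{Step 2: the product.} Fix $M\ge2$ and $\psi_0,\psi_1\perp\Omega$, and set
\[
Z_M=\la\Omega+\psi_1,T^M(\Omega+\psi_0)\ra .
\]
Use \eqref{IE} in each factor and insert $1=\sum_SQ_S$ between consecutive factors. Then $Z_M$ is the sum of the amplitudes
\[
\la\Xi_1,T_{\cY_M}Q_{S_{M-1}}T_{\cY_{M-1}}\cdots Q_{S_1}T_{\cY_1}\Xi_0\ra,\qquad\Xi_i\in\{\Omega,\psi_i\}.
\]
We encode the data of an amplitude as a set of \emph{events}, with supports in $\bX=\bL\times\{1,\dots,M\}$:
\begin{itemize}
\item an \emph{interaction} for each $Y\in\cY_j$, with support $Y^+\times\{j\}$;
\item a \emph{bond} for each $z\in S_j$, with support $\{z\}^+\times\{j,j+1\}$;
\item the \emph{initial event} if $\psi_0$ is chosen, with support $\bL\times\{1\}$;
\item the \emph{final event} if $\psi_1$ is chosen, with support $\bL\times\{M\}$.
\end{itemize}
Every set of events arises exactly once. A polymer $\pi$ is a connected set of events, and its weight $w(\pi)$ is its amplitude.

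The amplitude of any set of events is the product of the weights of its components. To see this, associate with each component and each time $j$ the set $X_j$ of sites lying in its own $S_{j-1}$, $S_j$ or $\bigcup\cY_j$. Put $X_1=\bL$ if it contains the initial event, and $X_M=\bL$ if it contains the final one. For fixed $j$, the sets $X_j$ of different components are separated. By (A3), on the tensor product of the spaces $\cF_{X_j}$ each $T(\one_{\cY'})$ with $\cY'\subset\cY_j$ factorizes. Hence so does $T_{\cY_j}$, and the same is clear for $Q_{S_j}$.

By induction on $j$, the vector obtained after $j$ steps is the exterior product of the vectors obtained from the components. All of these are even, except possibly the one issuing from $\psi_0$, so no signs occur. The final pairing with $\Omega$ is multiplicative. If instead the final event is present, all other components have $X_M=\emptyset$ and their vectors are multiples of $\Omega$. This proves the factorization, so $Z_M$ is the partition function of Theorem \ref{thm KP}.

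\emph{Step 3: convergence.} Let $t(\pi)$ be $\tau\gamma$ times the number of bonds of $\pi$. Apply \eqref{slice} in each slice, after writing $\psi_0=\sum_SQ_S\psi_0$, and then apply Lemma \ref{lem star}. We find
\[
|w(\pi)|e^{t(\pi)}\le\sum\prod_\sigma p(\sigma).
\]
Here the sum is over the ways of grouping the interactions of each slice into stars, and $\sigma$ runs over the stars, bonds and boundary events. The weights are
\begin{gather*}
p(z;Y_1,\dots,Y_m)=\prod_{i=1}^me^6C_1\epsilon_{Y_i},\qquad p(\text{bond})=e^{-\tau(g_2-\gamma)},\\
p(\text{initial})=2^{|\bL|}\|\psi_0\|,\qquad p(\text{final})=\|\psi_1\|.
\end{gather*}
The support of a star is the union of the supports of its interactions. Each grouping gives a connected set of objects with the same support as $\pi$, and this set determines $\pi$. By Lemma \ref{lem tree}, condition \eqref{KPcond} holds as soon as $\sum_{\sigma\ni x}p(\sigma)e^{2|\sigma|}\le\log2$ for all $x$. This sum is at most
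\[
2D_0e^{4D_0}e^{-\tau(g_2-\gamma)}+\sum_{m\ge1}6D_0m\big(e^{6+12D_0}C_1\delta\big)^m+e^{2|\bL|}\big(2^{|\bL|}\|\psi_0\|+\|\psi_1\|\big).
\]
In the middle term we first chose the member of the star whose support contains $x$, then the centre, and then the other members.

Choose $\tau$ so that the first term is at most $1/5$, and then $\delta$ so that the second is at most $1/5$. These choices depend only on $D_0,g_1,\gamma$. The third term is at most $1/5$ when $\psi_0,\psi_1$ lie in a small ball of $\Omega^\perp$, whose radius depends on $\bL$ but not on $M$. From now on we assume this.

\emph{Step 4: the spectrum.} Only bonds join different times. So a cluster occupying exactly the times $j,\dots,j+n$ has at least $n$ bonds. By \eqref{KPbound}, these clusters contribute at most $|\bL|e^{-\tau\gamma n}$ in absolute value to $\log Z_M$. The error terms below may depend on $\bL$.

Since $T_\emptyset\Omega=\Omega$, the weights of polymers without boundary events are invariant under time shifts and independent of $M,\psi_0,\psi_1$. The clusters made of such polymers therefore contribute
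\[
\sum_{n=0}^{M-1}(M-n)\alpha_n=M\alpha+\alpha'+O(e^{-\tau\gamma M}),
\]
where $|\alpha_n|\le|\bL|e^{-\tau\gamma n}$, $\alpha=\sum_n\alpha_n$ and $\alpha'=-\sum_nn\alpha_n$. In the same way, the clusters containing the initial event but not the final one contribute $\beta_0(\psi_0)+O(e^{-\tau\gamma M})$. Those containing the final event but not the initial one contribute $\beta_1(\psi_1)+O(e^{-\tau\gamma M})$. Those containing both contribute $O(e^{-\tau\gamma M})$. Thus
\begin{equation}\label{asympt}
Z_M=e^{M\alpha}\Big(e^{\alpha'+\beta_0(\psi_0)+\beta_1(\psi_1)}+O(e^{-\tau\gamma M})\Big).
\end{equation}

For $\psi_0=\psi_1$ we have $Z_M>0$ for all $M$, so $e^\alpha=e^{-\tau E}$ with $E$ real. By \eqref{asympt}, the spectral measure of $\Omega+\psi_0$ for $H$ is supported in $\{E\}\cup[E+\gamma,\infty)$. These vectors span $\cF$, so the spectrum of $H$ lies in the same set. Finally, the spectral projection $P_E$ on $\{E\}$ satisfies
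\[
\la\Omega+\psi_1,P_E(\Omega+\psi_0)\ra=e^{\alpha'}e^{\beta_0(\psi_0)}e^{\beta_1(\psi_1)}\ne0 .
\]
Hence $P_E\Omega\ne0$, and every $P_E(\Omega+\psi_0)$ is a multiple of $P_E\Omega$. So $P_E$ has rank one.
\end{proof}

\section{Proof of Theorems \ref{thm low} and \ref{thm main} and Corollary \ref{cor hall}}\label{sec proof}

We prove the two theorems together. The case $\lambda=0$ is trivial, and in Theorem \ref{thm low} we may change the sign of $v$. So we assume $\lambda>0$. We use the objects introduced before Lemma \ref{lem diag}. The scale $L$ will be taken large, and then $\lambda$ small. The constants $C,c$ do not depend on $L$, $\lambda$ or $\ell$.

\subsection{The enlarged system}
Write $\fK=L^2(\mathcal B)$, where $\mathcal B$ is the disjoint union of the cubes $B_z$. A point $\xi=(x,z)\in\mathcal B$ has a position $x$ and a label $z$. Let $\bP=UPU^*$, which commutes with $\be$. We work on $\cF=\cF(\fK\oplus\fK)$, with $\mathfrak k_z=L^2(B_z)\oplus L^2(B_z)$.

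In terms of fields at a point, \eqref{Psi} reads
\[
\Psi_\xi=\mathsf b_\xi+r_\xi,\qquad r_\xi=-\mathsf b(p_\xi)+\mathsf c^*(\overline{p_\xi}),\qquad p_\xi=\bP(\cdot,\xi).
\]
Splitting $p_\xi$ according to the label gives $r_\xi=\sum_{u\in\bL}r_{\xi,u}$, where $r_{\xi,u}$ involves only modes in $\mathfrak k_u$. By Lemma \ref{lem kernel},
\begin{equation}\label{rbound}
\|r_{\xi,u}\|\le Ce^{-c|z-u|},\qquad\xi=(x,z).
\end{equation}
Each $r_{\xi,u}$ anticommutes with the fields $\mathsf b_{\xi'}$.

Define the form
\begin{equation}\label{bigH}
\mathbf H[\psi]=\dG(\be\oplus\bar\be)[\psi]+\frac\lambda2\iint_{\mathcal B\times\mathcal B}v(x,x')\,\|\Psi_{\xi'}\Psi_\xi\psi\|^2\,d\xi\,d\xi',
\end{equation}
on the vectors for which the first term is finite and the integral converges absolutely. Notice that the potential ignores the labels.

By Section \ref{sec ph}, $\cF(\mathfrak q)$ reduces this form. After the particle--hole transformation, the restriction becomes, up to an additive constant,
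\[
\dG(\be(1-2\bP))+\lambda\sum_{i<j}v(x_i,x_j)\qquad\text{on }\cF(\fK).
\]
The projection $\Pi$ commutes with $\be(1-2\bP)$. It also commutes with functions of the position, since it only mixes labels. Hence $\cF(\operatorname{Ran}\Pi)$ reduces the last form. As $\be(1-2\bP)U=Uh$, the second quantization of $U$ identifies the restriction with $H_\lambda$.

In summary, $H_\lambda$ is, up to a constant, the restriction of $\mathbf H$ to a reducing subspace. Its $N_0$-particle sector is a reducing subspace which contains $\Omega$. It is therefore enough to show that $\mathbf H$ satisfies the conclusion of Proposition \ref{prop lattice}. Indeed, a simple ground state which is not orthogonal to $\Omega$ lies in every reducing subspace containing $\Omega$.

\subsection{The large part}
Write $z\sim z'$ if $|z-z'|\le2$, so that $D_0=5^d$. If $z\not\sim z'$, then $\operatorname{dist}(B_z,B_{z'})\ge L|z-z'|/3$. Put
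\[
s_{zz'}=1\quad\text{if }z\sim z',\qquad s_{zz'}=L^d\varrho(L|z-z'|/3)\quad\text{if }z\not\sim z'.
\]
By \eqref{V} and the monotonicity of $\varrho$,
\begin{equation}\label{sbound}
\begin{gathered}
\sup_{x\in B_z}\int_{B_{z'}}|v(x,x')|\,dx'\le Cs_{zz'},\\
\sum_{z'\not\sim z}s_{zz'}\le\vartheta(L):=C\int_{|x|\ge cL}\varrho(|x|)\,dx .
\end{gathered}
\end{equation}
Observe that $\vartheta(L)\to0$ as $L\to\infty$.

Let $K_z=\dG(e_z\oplus\bar e_z)\ge gn_z$ and $K^0=\sum_zK_z$. Let $m_z\le n_z$ be the number of $\mathsf b$-particles with label $z$. With $\xi=(x,z)$ and $\xi'=(x',z')$, set
\[
W_{zz'}[\psi]=\frac12\int_{B_z}\int_{B_{z'}}v(x,x')\,\|\mathsf b_{\xi'}\mathsf b_\xi\psi\|^2\,dx'\,dx,
\]
and define $\overline W_{zz'}$ in the same way with $|v|$. These are multiplication operators, so they commute with every $n_u$. The sum of all $W_{zz'}$ is the potential energy of the $\mathsf b$-particles. For distant labels we have
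\begin{equation}\label{far}
\overline W_{zz'}\le s_{zz'}L^{-d}(m_z^2+m_{z'}^2),\qquad z\not\sim z'.
\end{equation}

We claim that, under the hypotheses of either theorem,
\begin{equation}\label{coercive}
\sum_{z,z'}W_{zz'}\ge c\sum_{z,z'}\overline W_{zz'}+cL^{-d}\sum_zm_z^2-CK^0 .
\end{equation}
Assume first \eqref{S}. Divide each $B_z$ into at most $CL^d$ cubes of diameter at most $c_0$. By the Cauchy--Schwarz inequality, at least $cL^{-d}m_z^2-m_z$ ordered pairs of $\mathsf b$-particles with label $z$ lie in a common small cube. Then \eqref{coercive} follows from \eqref{S} and $m_z\le K_z/g$.

Under the hypotheses of Theorem \ref{thm low}, let $m_{z,Q}$ count the $\mathsf b$-particles with label $z$ in a cube $Q$ of Lemma \ref{lem pauli}. Each $Q$ meets boundedly many $B_z$, each $B_z$ meets at most $CL^d$ cubes $Q$, and $\varrho$ is bounded. Applying the lemma to each label, we get
\[
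\sum_{z,z'}\overline W_{zz'}+L^{-d}\sum_zm_z^2\le C\sum_{z,Q}m_{z,Q}^2\le CK^0,
\]
which again gives \eqref{coercive}.

We now define
\[
K=K^0+\lambda\sum_{z\sim z'}W_{zz'} .
\]
If $L$ is large, then \eqref{sbound}, \eqref{far} and \eqref{coercive} give
\begin{equation}\label{Klower}
K\ge(1-C\lambda)K^0+c\lambda\Big(\sum_{z\sim z'}\overline W_{zz'}+L^{-d}\sum_zm_z^2\Big).
\end{equation}
For small $\lambda$, the form $K$ is thus comparable with $K^0+\lambda\sum_{z\sim z'}\overline W_{zz'}$, and hence closed. It satisfies (A1) with $g_1=(g+\gamma)/2$. It also satisfies its part of (A3), because $W_{zz'}$ vanishes on $\cF_X$ unless $z,z'\in X$.

By \eqref{Klower}, the forms
\[
\kappa_z=c'\Big(K_z+\lambda\sum_{z'\sim z}\overline W_{zz'}+\lambda L^{-d}m_z^2\Big)
\]
satisfy $\sum_z\kappa_z\le K$ for a suitable constant $c'>0$. Put $\mathcal E_{zz'}=1+\kappa_z+\kappa_{z'}$. From the definition and \eqref{far}, for all $z,z'$,
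\begin{equation}\label{Ebound}
K_z+m_z\le C\mathcal E_{zz'},\qquad\lambda\overline W_{zz'}\le Cs_{zz'}\mathcal E_{zz'} .
\end{equation}

\subsection{The small part}
We have
\[
\Psi_{\xi'}\Psi_\xi=\mathsf b_{\xi'}\mathsf b_\xi+\sum_{u,u'}\Theta^{uu'}_{\xi\xi'},\qquad
\Theta^{uu'}_{\xi\xi'}=\delta_{uz}\,r_{\xi',u'}\mathsf b_\xi-\delta_{u'z'}\,r_{\xi,u}\mathsf b_{\xi'}+r_{\xi',u'}r_{\xi,u}.
\]
Write $k_{uu'}=e^{-c|u-z|-c|u'-z'|}$, omitting the dependence on $z,z'$. By \eqref{rbound},
\[
\|\Theta^{uu'}_{\xi\xi'}\psi\|\le Ck_{uu'}\big(\|\mathsf b_\xi\psi\|+\|\mathsf b_{\xi'}\psi\|+\|\psi\|\big).
\]
Together with \eqref{sbound}, this yields
\begin{equation}\label{Theta}
\int_{B_z}\int_{B_{z'}}|v|\,\|\Theta^{uu'}_{\xi\xi'}\psi\|^2\le Ck_{uu'}^2s_{zz'}\,(m_z+m_{z'}+L^d)[\psi]\le CL^dk_{uu'}^2s_{zz'}\,\mathcal E_{zz'}[\psi].
\end{equation}
For large $L$, the forms $\be$ and $\be_0$ are comparable by Lemma \ref{lem diag}. This fact, \eqref{far}, \eqref{Klower} and the first inequality in \eqref{Theta} show that the domain of \eqref{bigH} is the form domain of $K$.

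The difference $\mathbf H-K$ is a sum of terms of four kinds. In (iii) and (iv) the integrals are over $B_z\times B_{z'}$.
\begin{enumerate}
\item[(i)] The second quantization of $\operatorname{Re}\la F_z,J_{zz'}F_{z'}\ra$, together with its conjugate for the $\mathsf c$-particles. It involves the sites $z,z'$. By Lemma \ref{lem diag} it is bounded by $CL^{-1}e^{-c|z-z'|}\mathcal E_{zz'}$.
\item[(ii)] The terms $\lambda W_{zz'}$ with $z\not\sim z'$. By \eqref{Ebound} they are bounded by $Cs_{zz'}\mathcal E_{zz'}$.
\item[(iii)] The terms $\lambda\operatorname{Re}\iint v\,\la\mathsf b_{\xi'}\mathsf b_\xi\psi,\Theta^{uu'}_{\xi\xi'}\psi\ra$, which involve $z,z',u,u'$. By the Cauchy--Schwarz inequality, \eqref{Ebound} and \eqref{Theta}, they are bounded by $C(\lambda L^d)^{1/2}k_{uu'}s_{zz'}\mathcal E_{zz'}$.
\item[(iv)] The terms $\frac\lambda2\operatorname{Re}\iint v\,\la\Theta^{uu'}_{\xi\xi'}\psi,\Theta^{ww'}_{\xi\xi'}\psi\ra$, which involve $z,z',u,u',w,w'$. By \eqref{Theta} they are bounded by $C\lambda L^dk_{uu'}k_{ww'}s_{zz'}\mathcal E_{zz'}$.
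\end{enumerate}

Let $\Phi_Y$ be the sum of the terms whose set of sites is $Y$. Each term is even in the creation and annihilation operators of the modes at those sites, and involves no others. So (A2) and (A3) hold, with $\epsilon_Y$ the sum of the coefficients of $\mathcal E_{zz'}$ in the corresponding bounds. If any one of the indices is fixed, the sum over the others converges by \eqref{sbound}. Hence
\[
\sup_z\sum_{Y\ni z}\epsilon_Y\le C\Big(L^{-1}+\vartheta(L)+(\lambda L^d)^{1/2}+\lambda L^d\Big).
\]

Let $\delta=\delta(5^d,g_1,\gamma)$ be given by Proposition \ref{prop lattice}. Choose $L_0\ge1$ so that, for $L\ge L_0$, the previous requirements on $L$ hold and the first two terms contribute at most $\delta/2$. Set $\ell_0=8L_0$. For each $\ell\ge\ell_0$ there is $L\in[L_0,2L_0]$ such that $\ell/L$ is an integer not smaller than $4$. Finally choose $\lambda_0$ so that, for $\lambda\le\lambda_0$ and $L\le2L_0$, the previous requirements on $\lambda$ hold and the last two terms contribute at most $\delta/2$. Proposition \ref{prop lattice} now applies to $\mathbf H$. This proves Theorems \ref{thm low} and \ref{thm main}. \qed

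\begin{remark}
The smeared interaction of \cite{GNRS} is an easier case, and it needs no stability condition in any dimension. There the field at $x$ is replaced by the annihilation operator of a function $\varphi_x$ with $|\varphi_x(y)|\le Ce^{-|x-y|}$. In \eqref{bigH}, use the fields $\Psi(U\varphi_x)$ and integrate over $\Lambda\times\Lambda$. The same subspace reduces $\mathbf H$. By Lemma \ref{lem kernel}, $\Psi(U\varphi_x)$ is a sum over $u$ of operators on the modes in $\mathfrak k_u$, of norm at most $Ce^{-c\operatorname{dist}(x,B_u)}$. The interaction is thus a sum of bounded terms on at most four sites, whose norms add up to at most $C|\lambda|L^d$ per site. Proposition \ref{prop lattice} applies with $K=K^0$.
\end{remark}

\subsection{Proof of Corollary \ref{cor hall}}
For $V_1=0$ and every $\theta$, the spectrum of $h_\theta+2\nu B$ consists of the Landau levels $(2k+1)B$, $k\ge0$, each of multiplicity $B\ell^2/2\pi$. Replace $(V_1,\lambda)$ by $(sV_1,s\lambda)$, with $0\le s\le1$. Then \eqref{H} holds for all $(\theta,s)$, and $N_0=\nu B\ell^2/2\pi$. The constants $\lambda_0,\ell_0$ do not depend on the connection, so the many-body Hamiltonian is $\gamma$-gapped for all $(\theta,s)$.

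Since $|v|\le C'/|x-y|$, the interaction in the $N_0$-particle sector is infinitesimally form bounded with respect to the kinetic energy. The ground state projection is therefore a smooth function of $(\theta,s)$. Shifts of $\theta$ by $2\pi m$, $m\in\Z^2$, are implemented by the gauge transformations $e^{2\pi im\cdot x/\ell}$. So the ground states form a line bundle over $(\R^2/2\pi\Z^2)\times[0,1]$, and its Chern number over the torus does not depend on $s$. At $s=0$ it is the determinant bundle of the first $\nu$ Landau levels, whose Chern number is $\nu$ \cite{TKNN,NTW}. \qed

\end{document}
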